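\documentclass[a4paper,11pt]{article}

\usepackage{microtype}
\usepackage[utf8]{inputenc}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}

\newcommand{\dl}{\mathsf{dl}}

\title{Searching Staircase Matrices in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a {\em staircase matrix}, the non-blank entries of every row form a prefix that is at least as long as in the previous row. If such a matrix is totally monotone, then its row maxima can be found in linear time with the SMAWK algorithm. Its row minima are harder to find. For an $n\times n$ matrix, the best known deterministic bound has been $O(n\alpha(n))$, due to Klawe and Kleitman (1990). Chan (2021) obtained $O(n)$ expected time with a randomised algorithm for the special case of Monge matrices.

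We give a deterministic algorithm that finds all row minima of a totally monotone $m\times n$ staircase matrix in optimal $O(m+n)$ time. It only compares entries of the same row, and it is online, so a column may depend on the minima reported so far. It follows that one-dimensional dynamic programming under the inverse quadrangle inequality takes $O(n)$ time, and that two sequences of length $n$ can be aligned in $O(n^2)$ time for any concave gap cost. We also obtain a linear bound for every totally monotone partial matrix whose rows and columns are contiguous.
\end{abstract}

\section{Introduction}
Many problems on sequences are solved by dynamic programming in which every value is the best entry in a row of some implicitly given matrix. Often the matrix has enough structure for most of its entries never to be evaluated. A matrix $A$ is {\em totally monotone} if, for all rows $r<r'$ and columns $x<y$,
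\begin{equation}
\label{eq:tm}
A[r,x]\leq A[r,y] \quad\Longrightarrow\quad A[r',x]\leq A[r',y].
\end{equation}
The standard examples are anti-Monge matrices, which satisfy $A[r,x]+A[r',y]\geq A[r,y]+A[r',x]$, and Monge matrices with the order of columns reversed. The basic result on such matrices is the SMAWK algorithm~\cite{SMAWK}.
\begin{theorem}[Aggarwal, Klawe, Moran, Shor and Wilber, 1987]
\label{thm:smawk}
All row minima, and all row maxima, of a totally monotone $m\times n$ matrix can be found in $O(m+n)$ time, using only comparisons between entries of the same row.
\end{theorem}

In dynamic programming a value depends only on the earlier ones, so the matrix is usually triangular rather than rectangular. We call a matrix with blanks a {\em staircase matrix} if the non-blank entries of every row form a prefix, and the lengths of these prefixes do not decrease from top to bottom. A matrix with blanks is totally monotone if~\eqref{eq:tm} holds whenever its four entries are non-blank.

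For staircase matrices, maxima and minima behave differently. The row maxima move to the right as we go down, and can still be found in linear time~\cite{AK}. For instance, Gawrychowski, Manea and Serafin~\cite{GMS} rely on this to assemble a longest $k$-rollercoaster from longest monotone subsequences. The row minima, on the other hand, may jump back and forth, as in Figure~\ref{fig:example}: a new column can be the best one for a while, until an older column overtakes it for good.

\begin{figure}[htb]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
\textbf{0} & & & & \\ \hline
4 & \textbf{3} & & & \\ \hline
7 & 7 & \textbf{6} & & \\ \hline
\textbf{9} & 10 & 10 & 11 & \\ \hline
10 & 12 & 13 & 15 & \textbf{8}\\ \hline
\end{tabular}
\caption{A totally monotone staircase matrix. Its row minima lie in columns $1,2,3,1,5$.}
\label{fig:example}
\end{figure}

The problem of finding these minima arose in the 1980s, in molecular biology and in computational geometry. Miller and Myers~\cite{MM} and Galil and Giancarlo~\cite{GG}, motivated by sequence alignment with concave gap costs, solved it in $O(n\log n)$ time with a stack of candidates and binary search. Aggarwal and Klawe~\cite{AK} obtained $O(n\log\log n)$ time. Klawe and Kleitman~\cite{KK} then came within a factor of the inverse Ackermann function $\alpha(n)$ of linear time.
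\begin{theorem}[Klawe and Kleitman, 1990]
All row minima of a totally monotone $n\times n$ staircase matrix can be found in $O(n\alpha(n))$ time.
\end{theorem}
\noindent (We state all earlier results in our convention, which differs from some of the original ones by a reflection or a change of sign.)

Whether the factor $\alpha(n)$ is necessary has remained open. Larmore~\cite{Larmore} designed an asymptotically optimal algorithm without determining its running time. Klawe~\cite{Klawe} proved that $\Omega(n\alpha(n))$ evaluations are needed for a wider class of partial matrices, in which every column is non-blank on an arbitrary interval of rows. Three decades later, Chan~\cite{Chan} removed the factor for Monge staircase matrices with a randomised algorithm. To the best of our knowledge, the bound of Klawe and Kleitman has not been improved for deterministic algorithms, even in the Monge case, nor for general totally monotone matrices, even with randomisation. See~\cite{Papadopoulos} for a recent application that uses both bounds.

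The same gap appears in one-dimensional dynamic programming, that is, in the recurrence
\begin{equation}
\label{eq:dp}
E[j]=\min_{0\leq k<j}\bigl(F[k]+w(k,j)\bigr)\qquad\text{for } j=1,\ldots,n,
\end{equation}
where $F[0]$ is given and $F[k]$ is computed from $E[k]$ in constant time. If $w$ satisfies the quadrangle inequality, then $O(n)$ time suffices~\cite{Wilber,GP90,LS}. If $w$ satisfies the {\em inverse quadrangle inequality}
\begin{equation}
\label{eq:iqi}
w(a,c)+w(b,d)\geq w(a,d)+w(b,c)\qquad\text{for all } a<b<c<d,
\end{equation}
as it does when $w(k,j)$ is a concave function of $j-k$, then the known bound is $O(n\alpha(n))$~\cite{KK}. The survey~\cite{GP92} covers both cases.

\subparagraph{Our contributions.} We show that the factor $\alpha(n)$ is not needed.

Firstly, we find all row minima of a totally monotone $m\times n$ staircase matrix deterministically in $O(m+n)$ time (Theorem~\ref{thm:main}). The algorithm is online: it reports the minimum of a row before it looks at any column that starts in a later row. Unlike the algorithm of Klawe and Kleitman, it does not recurse on submatrices. We keep a stack of candidate columns, but we do not search for the row in which a new column is overtaken by its predecessor. Instead, each new column performs one step of such a search, from both ends of the relevant range, and the next column continues from there. This tells us only roughly when a column can be the best one, so from some row onwards we have to watch it. Watching a column for $D$ rows costs $O(\log^2 (D+2))$ time, and the main part of the proof shows that long watches are rare enough for these costs to have a linear sum.

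Secondly, we solve recurrence~\eqref{eq:dp} under condition~\eqref{eq:iqi} in $O(n)$ time (Corollary~\ref{cor:dp}). Hence, two sequences of length $n$ can be aligned with an arbitrary concave gap cost in $O(n^2)$ time instead of $O(n^2\alpha(n))$ (Corollary~\ref{cor:align}). This matches Gotoh's bound for affine gap costs~\cite{Gotoh}.

Thirdly, we extend the linear bound to all totally monotone partial matrices in which every row and every column is contiguous (Theorem~\ref{thm:partial}). By the lower bound of Klawe, contiguous columns alone would not be enough.

Several of our ingredients are known. The stack of candidates comes from~\cite{MM,GG}, and discarding a candidate after one comparison in its last possible row comes from SMAWK. Searching with growing steps goes back to Bentley and Yao~\cite{BY}, and sharing one search among many elements is reminiscent of maximum finding with threshold queries~\cite{Gao}. The structure of Section~\ref{sec:watch} is a variant of the folklore Li Chao tree.

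Section~\ref{sec:prel} fixes the model, and Section~\ref{sec:watch} explains how columns are watched. The main algorithm and its analysis are in Section~\ref{sec:main}. Sections~\ref{sec:dp} and~\ref{sec:partial} derive the consequences.

\section{Preliminaries}
\label{sec:prel}
Let $A$ be a totally monotone staircase matrix with rows $0,\ldots,m-1$ and columns $1,\ldots,n$. Column $x$ is non-blank exactly in the rows $r\geq s(x)$, where $0=s(1)\leq s(2)\leq\cdots\leq s(n)<m$. If $x<y$, then $x$ is {\em older} than $y$ and $y$ is {\em newer} than $x$. Two entries of the same row can be compared in constant time. Logarithms are binary.

For two columns that are non-blank in row $r$, we say that $x$ {\em beats} $y$ in row $r$ if $A[r,x]<A[r,y]$, or if $A[r,x]=A[r,y]$ and $x<y$. This is a linear order on the non-blank entries of the row, and we want to find its first element, the {\em best} column of the row. Condition~\eqref{eq:tm} and its contrapositive give the following.

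\begin{observation}
\label{obs:beat}
Let $x<y$. If $x$ beats $y$ in row $r$, then it does so in all rows $r,\ldots,m-1$. If $y$ beats $x$ in row $r$, then it does so in all rows $s(y),\ldots,r$.
\end{observation}

We use nothing about $A$ other than that every row is linearly ordered and that Observation~\ref{obs:beat} holds. In particular, if total monotonicity is defined with strict inequalities in~\eqref{eq:tm}, it is enough to break ties in favour of the newer column.

In the {\em online} problem, $m$ is known in advance and the computation proceeds in {\em rounds} $t=0,\ldots,m-1$. In round $t$, the columns $x$ with $s(x)=t$ are {\em released}, and then the best column of row $t$ has to be reported. The algorithm may access any non-blank entry of a released column, also in a row after $t$, but it has no access to the other columns. We say that a column is {\em beaten} in a row if some released column beats it there.

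By repeating the last row, we may assume that $m$ is a power of two. A {\em dyadic interval} is a set of $2^h$ consecutive rows, the first of which is divisible by $2^h$.

\section{Watching a Column in $O(\log^2 D)$-Time}
\label{sec:watch}
We first describe an auxiliary structure that finds the best among a changing set of columns. It accepts the columns in any order, and the cost of a column depends only on how long it stays in the set. In round $t$, it supports the following operations.
\begin{itemize}
\item {\em Order a watch} on a released column $x$, with an {\em alarm} $a\in\{t,\ldots,m-1\}$.
\item {\em Cancel} a given watch.
\item {\em Query}. This is done exactly once per round, after the other operations. A watch is {\em active} in this query if its alarm is at most $t$ and it has not been cancelled. The query returns a released column or nothing. For every column $x$ with an active watch, the result must be $x$ or a column that beats $x$ in row $t$.
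\end{itemize}
The {\em duration} $D$ of a watch is the number of queries in which it is active, and its {\em cost} is $\log^2(D+2)$. In particular, a watch cancelled before its alarm has cost $1$.

\begin{lemma}
\label{lem:watch}
The operations can be implemented so that all rounds together take time proportional to $m$ plus the total cost of all watches.
\end{lemma}
\begin{proof}
Every dyadic interval is either empty or holds one released column. In round $t$, the intervals that start before row $t$ are empty. We say that $x$ is {\em covered} in row $r$ if some interval containing $r$ holds $x$, or holds a column that beats $x$ in row $r$.

For an interval $I$ that starts in row $t$ or later, $\textsc{Put}(x,I)$ works as follows. If $I$ is empty, it stores $x$ there, and if $I$ already holds $x$, it does nothing. Otherwise $I$ holds another column $y$. If $I$ is a single row, we keep the better of $x$ and $y$. If not, we compare them in the last row of the first half of $I$, and keep the winner in $I$. By Observation~\ref{obs:beat}, the winner beats the loser in the whole second half if the winner is older, and in the whole first half if it is newer. We recursively put the loser into the other half. Thus $\textsc{Put}(x,I)$ takes $O(1+\log|I|)$ time, covers $x$ in all rows of $I$, and keeps covered whatever was covered before.

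A watch on $x$ with alarm $a$ puts $x$ into consecutive dyadic intervals, each of them at the beginning of the query of the round in which that interval starts. The first interval is $\{a\}$. If an interval of length $L$ ends in row $r-1<m-1$, then the next one starts in row $r$, and has length $2L$ if $2L$ divides $r$, and length $L$ otherwise. Every length is used at most twice. Hence, a watch of duration $D$ uses $O(\log(D+2))$ intervals, each of length at most $2D$, and takes $O(\log^2(D+2))$ time. For every round we keep a doubly linked list of the watches whose next interval starts in that round. Cancelling a watch just removes it from its list.

The query of round $t$ first serves the list of round $t$. After that, every column with an active watch is covered in row $t$. Next, it goes through the intervals that start in row $t$ and have at least two rows, from the longest to the shortest. If such an interval holds a column, we take the column out and put it into both halves. This keeps everything covered, and afterwards all intervals containing $t$, except possibly $\{t\}$, are empty. We return the content of $\{t\}$ and empty it. Each interval is processed in this way once, which takes $\sum_{h\geq 0} (m/2^h)\cdot O(h+1)=O(m)$ time in total.
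\end{proof}

\section{Computing the Row Minima in $O(m+n)$-Time}
\label{sec:main}

We maintain a stack of columns, with the oldest one at the bottom and the newest one at the top. Every column $x$ on the stack has a {\em deadline} $\dl(x)$, fixed when $x$ is pushed, such that $x$ is beaten in all rows after $\dl(x)$.

Two adjacent columns on the stack, a lower one $x$ and an upper one $y$, form a {\em link}. The link is created when $y$ is pushed and disappears when $y$ is popped. Its {\em drop} is $\dl(x)-\dl(y)$. Every link owns a watch on its lower column, and the alarm of this watch is also called the alarm of the link. The lower column will be beaten in all remaining rows before the alarm. When a link disappears, we cancel its watch.

A link is {\em open}, {\em closed} or {\em cut}. The only possible change of type is from open to closed. When this happens, we cancel the watch of the link and order another one, with a new alarm. Finally, every link gets a {\em rank} when it is created. The rank is $1$ plus the rank of the link directly below, if that link exists and is open, and $1$ otherwise.

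\subparagraph{Description of the algorithm.}
Round $t$ has three steps. First, we pop the top column if its deadline is less than $t$. Second, we call \textsc{Insert} (Algorithm~\ref{alg:insert}) for the columns released in this round, from the oldest to the newest. Third, we query the structure of Lemma~\ref{lem:watch}, and report the better, in row $t$, of the top column and the returned column (if any).

The idea of \textsc{Insert} is as follows. Let $z$ be the new column and $y$ the top one, and let $\ell$ be the rank that their link would get. Unless $z$ makes $y$ useless, $y$ overtakes $z$ somewhere between rows $t$ and $\dl(y)$. We probe this range at distance $\ell^3$ from both of its ends. If the overtaking happens between the probes, then the link is open, and the next column will probe with a longer step. If it happens close to $t$, then the link is cut: we have to watch $y$ at once, but $z$ gets an early deadline. If it happens close to $\dl(y)$, then we try to postpone the alarms of all links that took part in the search, and close them.

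\begin{algorithm}[htb]
\caption{Inserting column $z$ in round $t$}
\label{alg:insert}
\begin{algorithmic}[1]
\Procedure{Insert}{$z$}
\While{the stack is not empty}
  \State $y\gets$ the top column
  \State $\ell\gets$ the rank that a new link on top of the stack would get
  \State $u\gets t+\ell^3$, \ $v\gets \dl(y)-\ell^3$
  \If{$z$ beats $y$ in row $\dl(y)$}
    \State pop $y$ \label{ln:pop}
  \ElsIf{$\dl(y)=t$}
    \State \Return \Comment{$z$ is discarded} \label{ln:discard}
  \ElsIf{$u>v$, or else $y$ beats $z$ in row $u$}
    \State push $z$ with $\dl(z)=\min\{\dl(y)-1,\,t+2\ell^3\}$ \label{ln:cut}
    \State make the new link cut, with alarm $t$, and \Return
  \ElsIf{$y$ beats $z$ in row $v$}
    \State push $z$ with $\dl(z)=v$ \label{ln:open}
    \State make the new link open, with alarm $u$, and \Return
  \Else
    \State let $x_1,\ldots,x_\ell=y$ denote the top $\ell$ columns, from the lowest one
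    \State scanning from the top, find the largest $k$ such that $x_k$ beats $z$ in row $v$ \label{ln:scan}
    \If{$k$ exists}
      \State pop $x_\ell,\ldots,x_{k+1}$ \Comment{$k<\ell$, as $z$ beats $y$ in row $v$} \label{ln:popmany}
    \Else
      \State push $z$ with $\dl(z)=\dl(y)-1$ \label{ln:closed}
      \State make the top $\ell$ links closed, each with alarm $v$, and \Return \label{ln:close}
    \EndIf
  \EndIf
\EndWhile
\State push $z$ with $\dl(z)=m-1$ \label{ln:bottom}
\EndProcedure
\end{algorithmic}
\end{algorithm}

We call an execution of line~\ref{ln:close} a {\em closing of size $\ell$}. The next proposition describes the shape of the stack. It also shows that the columns $x_1,\ldots,x_\ell$ exist.

\begin{proposition}
\label{prop:shape}
The following holds in round $t$ after the first step and after each iteration of the loop of \textsc{Insert}, as well as at the end of the round.
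\begin{enumerate}
\item[(a)] The deadlines strictly decrease from the bottom to the top, and all of them are at least $t$.
\item[(b)] An open link of rank $\ell$ has drop $\ell^3$.
\item[(c)] Every maximal block of consecutive open links has ranks $1,2,\ldots,j$, from the bottom, for some $j$. It either ends at the top of the stack, or lies directly below a cut link of rank $j+1$. Every cut link of rank greater than $1$ lies directly above such a block.
\end{enumerate}
\end{proposition}
\begin{proof}
The deadlines are distinct, so at most one column, the top one, has deadline $t-1$ when round $t$ begins, and the first step pops it. In lines~\ref{ln:cut} and~\ref{ln:closed} we have $\dl(y)>t$, and in line~\ref{ln:open} we have $v\geq u>t$. So $t\leq \dl(z)<\dl(y)$ in all three cases, which gives~(a). Part~(b) follows from line~\ref{ln:open}. Part~(c) is preserved by pops and, by the definition of ranks, by creating an open or a cut link. Just before a closing of size $\ell$, there are exactly $\ell-1$ consecutive open links below the new link. All of them become closed, so a whole block disappears and the other blocks are not affected.
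\end{proof}

\begin{lemma}
\label{lem:correct}
In every round $t$, the algorithm reports the best column of row $t$.
\end{lemma}
\begin{proof}
We show that the following invariants hold, where $t$ is the current round.
\begin{enumerate}
\item A column $x$ on the stack is beaten in all rows after $\dl(x)$.
\item A column that has been popped or discarded is beaten in all rows $r\geq t$.
\item The lower column of a link with alarm $a$ is beaten in all rows $r$ with $t\leq r<a$.
\end{enumerate}
Once such a statement is true for a column, it remains true. So it is enough to check the moments when a column is pushed, popped or discarded, or an alarm is set. Each check uses Observation~\ref{obs:beat}.

The first invariant is vacuous in line~\ref{ln:bottom}. Whenever $z$ is pushed on top of $y$, we know that $y$ beats $z$ in row $\dl(y)$, and hence in all later rows. This settles the case $\dl(z)=\dl(y)-1$. If $\dl(z)=t+2\ell^3<\dl(y)-1$ in line~\ref{ln:cut}, then $u\leq v$, so $y$ beats $z$ from row $u\leq \dl(z)$ onwards. In line~\ref{ln:open}, $y$ beats $z$ from row $v=\dl(z)$ onwards.

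For a column popped in the first step of a round, the second invariant follows from the first. In line~\ref{ln:pop}, $z$ beats $y$ in rows $t,\ldots,\dl(y)$, and the first invariant takes care of the later rows. In line~\ref{ln:discard}, $y$ beats $z$ from row $t$ onwards. Now consider line~\ref{ln:popmany} and $k<j\leq \ell$. In row $v$, $x_k$ beats $z$ and $z$ beats $x_j$, so $x_k$ beats $x_j$ too. Therefore $x_j$ is beaten by the newer column $z$ in rows $t,\ldots,v$, and by the older column $x_k$ from row $v$ onwards.

The third invariant is vacuous for a cut link. When an open link is created, $z$ beats $y$ in row $u$, and so in rows $t,\ldots,u$. In a closing, the lower columns of the affected links are $x_1,\ldots,x_\ell$. Column $z$ beats each of them in row $v$, and so in rows $t,\ldots,v$.

Let $x$ be the best column of row $t$. By the second invariant, $x$ is on the stack in the third step of round $t$. If $x$ is not the top column, then by the third invariant it has an active watch, so the query returns $x$. In both cases $x$ is reported.
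\end{proof}

Every column is pushed at most once, so at most $n$ links are ever created. Every link is closed at most once, so the sizes of all closings sum up to at most $n$. The scan in line~\ref{ln:scan} takes time proportional to the number of columns popped in line~\ref{ln:popmany}, or to the size of the closing that follows it. The rest of an iteration takes constant time, and every iteration either pops a column or ends the call. Thus we have the following.

\begin{observation}
\label{obs:stack}
Apart from the operations of Lemma~\ref{lem:watch}, the algorithm takes $O(m+n)$ time. It orders at most $2n$ watches.
\end{observation}

It remains to bound the total cost of the watches of positive duration. We do this separately for the different types of links.

\subparagraph{Watches of open and cut links.}
A cut link leaves little room for the deadlines above it, and because of this cut links are rare.

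\begin{lemma}
\label{lem:cuts}
At the end of any round, any $q$ consecutive links on the stack include $O(\sqrt q)$ cut links.
\end{lemma}
\begin{proof}
Let $t$ be the round, and let $e$ be a cut link of rank $\ell$. It was created in round $t$ or earlier, so its upper column has deadline at most $t+2\ell^3$. By Proposition~\ref{prop:shape}(a), the drops of the links above $e$ are positive and sum up to at most $2\ell^3$. In particular, the stack contains at most $2\cdot 9^3+1$ cut links of rank at most $9$.

Suppose that $\ell\geq 10$ and that there is a cut link $e'$ of rank at least $\ell$ above $e$. By Proposition~\ref{prop:shape}(c), there are open links of ranks $1,\ldots,\ell-1$ between $e$ and $e'$. Their drops sum up to
\[
1^3+2^3+\cdots+(\ell-1)^3=\frac{\ell^2(\ell-1)^2}{4}>2\ell^3,
\]
a contradiction. So the cut links of rank at least $10$ have distinct ranks.

Assume that $p$ of them occur among our $q$ links. A cut link of rank $\ell$ and the block of open links directly below it are $\ell$ links in total. These sets of links are disjoint, and all of them, except possibly the lowest one, are contained in our $q$ links. Hence $1+2+\cdots+(p-1)\leq q$, and $p=O(\sqrt q)$.
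\end{proof}

\begin{lemma}
\label{lem:first}
The watches of positive duration ordered for open and cut links have total cost $O(\sqrt{mn})$.
\end{lemma}
\begin{proof}
Consider a link created as open or cut. Its {\em lifetime} $\lambda$ is the number of rounds at the end of which it is on the stack and is not closed. These rounds are consecutive, and start with the round in which the link is created. The duration of its watch is at most $\lambda$. Moreover, the watch of an open link of rank $\ell$ has positive duration only if $\ell^3<\lambda$.

Fix $D=2^h\leq m$, and call a link {\em relevant} if this watch has positive duration and $D\leq\lambda<2D$. For a round $r$ divisible by $D$, let $Q_r$ be the set of links that were created in rounds $r-D+1,\ldots,r$ and are on the stack at the end of round $r$. These are the top $|Q_r|$ links of the stack at that moment. There are $m/D$ sets $Q_r$ and they are disjoint, so $\sum_r|Q_r|\leq n$. Since $\lambda\geq D$, every relevant link belongs to some $Q_r$, and is still open or cut at the end of that round $r$.

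By Lemma~\ref{lem:cuts}, $Q_r$ contains $O(\sqrt{|Q_r|})$ cut links. By Proposition~\ref{prop:shape}(c), its open links therefore belong to $O(\sqrt{|Q_r|})$ blocks. The ranks in a block are distinct, and a relevant open link has rank less than $(2D)^{1/3}$. Thus $Q_r$ contains $O(D^{1/3}\sqrt{|Q_r|})$ relevant links. By the Cauchy--Schwarz inequality, the number of all relevant links is
\[
O\Bigl(D^{1/3}\sum_r\sqrt{|Q_r|}\Bigr)=O\Bigl(D^{1/3}\sqrt{mn/D}\Bigr)=O\bigl(\sqrt{mn}\cdot 2^{-h/6}\bigr).
\]
Each of their watches has cost $O((h+1)^2)$, and the series $\sum_{h\geq 0}(h+1)^2\,2^{-h/6}$ converges.
\end{proof}

\subparagraph{Watches of closed links.}
A closed link is watched only shortly before its columns expire. Moreover, most links of a large closing have large drops, so few of them can be close to expiring at the same time.

\begin{lemma}
\label{lem:second}
The watches of positive duration ordered for closed links have total cost $O(m+n)$.
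\end{lemma}
\begin{proof}
Consider a closing of size $\ell$ in round $t$, with the notation of Algorithm~\ref{alg:insert}. It affects one link of each rank $1,\ldots,\ell$, and the link of rank $j$ has lower column $x_j$. For $j<\ell$ this link was open, so its drop is $j^3$. Since $\dl(x_\ell)=v+\ell^3$ and $u\leq v$, we have
\begin{equation}
\label{eq:closing}
v\geq t+\ell^3\qquad\text{and}\qquad \dl(x_j)\leq v+1^3+\cdots+\ell^3\leq v+\ell^4\quad\text{for } 1\leq j\leq \ell.
\end{equation}
The upper column of a link has a smaller deadline than the lower one, so the link of rank $j$ disappears before the query of round $\dl(x_j)$. Hence each of the $\ell$ new watches has duration at most $\ell^4$ and cost $O(\log^2(\ell+1))$.

Call a link of this closing {\em wide} if its rank $j$ satisfies $\sqrt\ell<j<\ell$. At most $\sqrt\ell+1$ links of the closing are not wide, and their watches cost $O(\sqrt\ell\,\log^2(\ell+1))=O(\ell)$ together. Over all closings, this is $O(n)$.

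Now fix $L=2^h$. Let $W$ be the set of wide links that belong to closings of size $L\leq\ell<2L$ and whose new watches have positive duration. Each of them has drop greater than $L^{3/2}$. A link $e\in W$ that was closed in round $t$ with alarm $v$ is on the stack at the end of all rounds $t,\ldots,v$. By~\eqref{eq:closing}, these include the $L^3$ rounds $r$ with $v-L^3<r\leq v$. We say that $e$ {\em marks} these $L^3$ rounds. If $e$ marks round $r$ then, again by~\eqref{eq:closing}, its lower column has deadline at most
\[
v+\ell^4<r+L^3+16L^4\leq r+17L^4.
\]
At the end of round $r$ the deadlines decrease along the stack and are at least $r$. So the drops of all links that mark round $r$ sum up to at most $17L^4$, and there are at most $17L^{5/2}$ such links. Counting the marks in two ways gives $|W|\cdot L^3\leq 17L^{5/2}m$, that is, $|W|\leq 17m\cdot 2^{-h/2}$. The watch of a link in $W$ has cost $O((h+1)^2)$, and the series $\sum_{h\geq 0}(h+1)^2\,2^{-h/2}$ converges. Thus the wide links contribute $O(m)$.
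\end{proof}

\subparagraph{Conclusion.}
The algorithm accesses only released columns, and it is correct by Lemma~\ref{lem:correct}. By Observation~\ref{obs:stack}, the watches of duration zero cost $O(n)$ in total. By Lemmas~\ref{lem:first} and~\ref{lem:second}, the other watches cost $O(\sqrt{mn}+m+n)=O(m+n)$. Together with Lemma~\ref{lem:watch} and Observation~\ref{obs:stack}, this proves our main result.

\begin{theorem}
\label{thm:main}
All row minima of a totally monotone $m\times n$ staircase matrix can be found online, by a deterministic algorithm, in $O(m+n)$ time. The algorithm accesses the matrix only by comparing two entries of the same row.
\end{theorem}

\section{Dynamic Programming with Concave Costs}
\label{sec:dp}
In this section we assume that all cost functions can be evaluated in constant time.

\begin{corollary}
\label{cor:dp}
If $w$ satisfies the inverse quadrangle inequality~\eqref{eq:iqi}, then the values $E[1],\ldots,E[n]$ of recurrence~\eqref{eq:dp}, together with indices attaining the minima, can be computed in $O(n)$ time.
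\end{corollary}
\begin{proof}
Let $A[j,k]=F[k]+w(k,j)$ for $0\leq k<j\leq n$, and let the other entries be blank. Up to a shift of indices, this is an $n\times n$ staircase matrix. For columns $a<b$ and rows $c<d$ with $b<c$, inequality~\eqref{eq:iqi} gives $A[d,a]-A[d,b]\leq A[c,a]-A[c,b]$, so $A$ is totally monotone. Column $k\geq 1$ starts in row $k+1$. It is therefore released only after the minimum $E[k]$ of row $k$ has been reported, and then $F[k]$ is known. So Theorem~\ref{thm:main} applies.
\end{proof}

The proof only needs $F[k]$ to become available before $E[k+1]$ is requested. We can therefore interleave many instances, as is done in~\cite{MM,GG} for sequence alignment. Consider two sequences of lengths $n_1,n_2\geq 1$. Let $\sigma(i,j)$ be the cost of matching the $i^\text{th}$ element of the first with the $j^\text{th}$ element of the second, and let $g(d)$ be the cost of a gap of length $d$. The cost of an optimal alignment is $C[n_1,n_2]$, where $C[0,0]=0$ and otherwise
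\[
C[i,j]=\min\Bigl\{C[i-1,j-1]+\sigma(i,j),\ \min_{0\leq k<j}\bigl(C[i,k]+g(j-k)\bigr),\ \min_{0\leq k<i}\bigl(C[k,j]+g(i-k)\bigr)\Bigr\},
\]
with the undefined terms omitted. The gap cost is {\em concave} if $g(d+1)-g(d)$ is non-increasing.

\begin{corollary}
\label{cor:align}
For every concave gap cost, an optimal alignment of two sequences of lengths $n_1$ and $n_2$ can be found in $O(n_1n_2)$ time.
\end{corollary}
\begin{proof}
For $a<b<c<d$, concavity gives $g(c-a)-g(c-b)\geq g(d-a)-g(d-b)$, so $w(k,j)=g(j-k)$ satisfies~\eqref{eq:iqi}. We keep one instance of the algorithm from Corollary~\ref{cor:dp} for every row of $C$ and one for every column, and we fill in $C$ row by row. To compute $C[i,j]$, we advance the instances of row $i$ (if $j>0$) and of column $j$ (if $i>0$) by one round. They need the values $C[i,j-1]$ and $C[i-1,j]$, which are known, and they return the two inner minima. The total time is $(n_1+1)\cdot O(n_2)+(n_2+1)\cdot O(n_1)$. The alignment itself is recovered by following the stored indices back from $C[n_1,n_2]$.
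\end{proof}

\section{Partial Matrices}
\label{sec:partial}
Finally, we consider matrices in which the non-blank entries are contiguous in every row and in every column. We assume that the first and the last non-blank position of every row are given. Such matrices can be split into staircases, an idea due to Aggarwal and Klawe~\cite{AK}. We include the short argument.

\begin{theorem}
\label{thm:partial}
Let $A$ be a totally monotone $m\times n$ matrix with blanks, whose non-blank entries are contiguous in every row and in every column. All row minima and all row maxima of $A$ can be found deterministically in $O(m+n)$ time.
\end{theorem}
\begin{proof}
Negating the entries and reversing the order of the columns preserves~\eqref{eq:tm}, so it is enough to find the minima. We delete the rows that are completely blank, and define which column beats which as in Section~\ref{sec:prel}. Then the following holds:
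\begin{itemize}
\item[($*$)] if $x<y$ and $x$ beats $y$ in some row, then $x$ beats $y$ in every later row in which both columns are non-blank.
\end{itemize}

We start with four special shapes. If the rows are prefixes of non-decreasing length, we apply Theorem~\ref{thm:main}. If they are prefixes of non-increasing length, we extend the order of every row by placing its blanks last, from left to right. Then $(*)$ holds for the whole rectangle. Indeed, if $y$ is blank in the later row then $x$ beats it there, and otherwise all four entries are non-blank. So we can apply Theorem~\ref{thm:smawk}. If the rows are suffixes of monotone length, we reverse the order of the rows and of the columns, without changing which entry beats which. This turns $(*)$ into its contrapositive, and so gives one of the first two cases.

In general, we greedily split the rows, from the top, into groups. Each group is a longest run of consecutive rows that have a common non-blank column. A column has non-blank entries in at most two groups. Otherwise it would be non-blank in all rows of some group and in the first row of the next one, and the former group could be extended.

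Consider a group with a common column $c$, restricted to the columns $x\geq c$. Its rows are prefixes. Since the columns are contiguous, no row is shorter than both some earlier and some later row of the group. Hence, cutting after a longest row gives two pieces with monotone row lengths. The columns $x\leq c$ are treated symmetrically, and we drop the completely blank columns of every piece. Each piece has one of the four special shapes. Every row belongs to two pieces and every column to at most eight, so all pieces are found and searched in $O(m+n)$ time. For every row we return the better of its two results.
\end{proof}

\end{document}
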